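\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\newcommand{\f}{\mathfrak{f}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Oct}{\mathbb{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\form}[2]{\langle #1,#2\rangle}

\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Jac}{J}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nalt}{N_{\rm alt}}

\allowdisplaybreaks[4]

\begin{document}

\title[A non-special Malcev algebra]{A Malcev algebra that does not embed into any alternative algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any field of characteristic different from $2$ and $3$ we exhibit a finite-dimensional nilpotent Malcev algebra that is not a subalgebra of the commutator algebra of any alternative algebra, so Malcev's speciality problem has a negative answer. This algebra is a homomorphic image of a special one and, in characteristic zero, its nilpotency class, seven, is the smallest possible.
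\end{abstract}
\maketitle

\section{Introduction}
\begin{center}
\emph{All algebras are defined over a field $k$ in which $6\neq 0$}
\end{center}

An algebra $A$ is \emph{alternative} when its associator $(x,y,z):=(xy)z-x(yz)$ is an alternating function. Associative algebras and octonion algebras are the basic examples. The commutator $[x,y]:=xy-yx$ turns an alternative algebra $A$ into an anticommutative algebra $A^-$ in which the Jacobian
\begin{displaymath}
\Jac(a,b,c):=[[a,b],c]+[[b,c],a]+[[c,a],b]
\end{displaymath}
equals $6(a,b,c)$ and obeys the law $\Jac(a,b,[a,c])=[\Jac(a,b,c),a]$. Anticommutative algebras with this law are the \emph{Malcev algebras}, introduced in \cite{M55} as the tangent algebras of analytic Moufang loops. If we abbreviate left-normed products by $[a,b,c]:=[[a,b],c]$, $[a,b,c,d]:=[[a,b,c],d]$, etc., then the law is equivalent to Sagle's identity \cite{S61}
\begin{equation}\label{eq:sagle}
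[[a,c],[b,d]]=[a,b,c,d]+[b,c,d,a]+[c,d,a,b]+[d,a,b,c].
\end{equation}

A Malcev algebra is \emph{special} if it is isomorphic to a subalgebra of $A^-$ for some alternative algebra $A$. Lie algebras are special by the Poincar\'e-Birkhoff-Witt Theorem. The \emph{speciality problem}, which goes back to Malcev, asks whether all Malcev algebras are special.

Positive answers are known for several classes. Filippov proved that semiprime Malcev algebras are special \cite{F83}. The same holds for the variety generated by the traceless octonions (Sverchkov \cite{Sv88}), for metabelian Malcev algebras (Pchelintsev \cite{P03}) and, in characteristic zero, for Malcev superalgebras on one odd generator (Shestakov and Zhukavets \cite{SZ06}) and for the free Malcev algebra of rank three (Kornev \cite{K14}). For an arbitrary Malcev algebra $\m$, P\'erez-Izquierdo and Shestakov \cite{PS04} constructed a universal enveloping algebra $U(\m)$ with a Poincar\'e-Birkhoff-Witt basis. In this algebra the associator alternates as long as one of its arguments lies in $\m$, but $U(\m)$ itself is not alternative in general. The problem is recorded as open in \cite{PS15}. To the best of our recollection, a negative answer has been announced in lectures by Shestakov, as joint work with Buchnev, Filippov and Sverchkov. We know of no written proof or description of their example, and we make no use of it.

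Our argument has a parallel in the work of P\'erez-Izquierdo and Shestakov on a different question, the rigidity of $U(\m)$ under co-Moufang deformations \cite{PS15}. They study the leading term of the coassociator of a deformation. The eigenvalues $2^n$ of the operator $Q(x)=\sum x_{(1)}x_{(2)}$ show that this term is a tensor in the elements of $\m$. The Moufang laws impose one symmetry on this tensor, cocommutativity imposes another, and the two are compatible only if three times the tensor is zero. We consider a hypothetical alternative envelope of a Malcev algebra, which we compare with the octonions. The defect is now a difference of triple Jordan products. Its lower order terms cancel, so it is symmetric, and the Moufang identities give it a second symmetry. The two symmetries again collide, and they yield $6=0$. The eigenspaces of $Q$ will serve to show that no such collision occurs in lower degree.

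The example is obtained by gluing two special algebras, the traceless octonions and a small algebra built from a Grassmann algebra. The latter is modelled on the free Malcev superalgebra on one odd generator, described by Shestakov in \cite{Sh03}. Looking for a non-special algebra among the quotients of a special one is an idea that Cohn used for Jordan algebras \cite{C54}.

We will prove that the Malcev algebra with generators $x_1,\dots,x_7$ and relations
\begin{equation}\label{eq:relations}
[x_1,x_2]=\Jac(x_1,x_2,x_3)=\Jac(x_1,x_4,x_5)=\Jac(x_2,x_6,x_7)=0
\end{equation}
is not special, and that it has a finite-dimensional non-special quotient in which all products of eight elements vanish (Theorem~\ref{thm:main}). We will also see that special Malcev algebras are not closed under homomorphic images, so that no set of identities characterizes them (Theorem~\ref{thm:images}). Finally, in characteristic zero, any Malcev algebra in which all products of seven elements vanish is special (Theorem~\ref{thm:six}).

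\section{Non-speciality}
We write $x\circ y:=xy+yx$. Only two identities of alternative algebras will be needed. Both are classical \cite{BK51,ZSSS82}, and a proof is included in the Appendix.

\begin{lemma}\label{lem:basic}
Any alternative algebra satisfies
\begin{enumerate}[1)]
\item $x\circ(y\circ z)-y\circ(x\circ z)=[x,y,z]-\frac13\Jac(x,y,z)$,
\item $[x,y]\circ\Jac(x,y,z)=0$.
\end{enumerate}
\end{lemma}

These identities will produce the two symmetries in the next lemma. We denote the set $\{p,q\}$ by $pq$. A function $f$ on the two-element subsets of a set is called \emph{additive} if
\begin{displaymath}
f(pq)+f(rs)=f(pr)+f(qs)\quad\text{for all distinct } p,q,r,s.
\end{displaymath}

\begin{lemma}\label{lem:additive}
Let $\eta(P|P')\in k$ be defined for all pairs of disjoint two-element subsets $P,P'$ of $\{1,\dots,7\}$. Assume that $\eta(P|P')=\eta(P'|P)$ and that $\eta(P|P')$ is additive in $P'$ for each $P$. Then there exist scalars $\gamma_{ij}=\gamma_{ji}$ such that
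\begin{displaymath}
\eta(pq|rs)=\gamma_{pr}+\gamma_{ps}+\gamma_{qr}+\gamma_{qs}.
\end{displaymath}
\end{lemma}
\begin{proof}
Let $f$ be an additive function on a set with at least five elements. The scalar $g_p:=\frac12(f(pq)+f(pr)-f(qr))$ does not change when $q$ or $r$ is replaced by another element, so it only depends on $p$. Clearly $f(pq)=g_p+g_q$.

Thus we can write $\eta(P|ij)=g^P_i+g^P_j$. Fix distinct $p,q,r,s$ and, for each of the three remaining indices $i$, put
\begin{displaymath}
d_i:=g_i^{pq}+g_i^{rs}-g_i^{pr}-g_i^{qs}.
\end{displaymath}
By symmetry $\eta(P|ij)$ is additive in $P$, which says that $d_i+d_j=0$ for $i\neq j$. As there are three indices, all the $d_i$ vanish. Hence $P\mapsto g^P_i$ is additive, and $g_i^{pq}=\gamma'_{pi}+\gamma'_{qi}$ for some scalars $\gamma'_{pi}$. The required formula holds with $\gamma'$ in place of $\gamma$. By the symmetry of $\eta$ it also holds with $\gamma_{ij}:=\frac12(\gamma'_{ij}+\gamma'_{ji})$.
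\end{proof}

Let $\Oct$ be the octonion algebra over $k$ with parameters $(-1,-1,-1)$, and let $\M\subseteq\Oct^-$ be the Malcev algebra of its traceless elements. We normalize the bilinear form of $\M$ by $a\circ b=-\frac12\form{a}{b}$. The halves $e_1,\dots,e_7$ of the usual imaginary units are an orthonormal basis, and each $e_l$ equals $\pm[e_i,e_j]$ for exactly three subsets $ij$. Put
\begin{displaymath}
\chi(a,b,c):=\tfrac13\Jac(a,b,c),\qquad \psi(a,b,c,d):=\form{\chi(a,b,c)}{d}.
\end{displaymath}
For $a,b,c\in\M$ we have, using Lemma~\ref{lem:basic} for the second equality,
\begin{equation}\label{eq:triple}
a\circ(b\circ c)=-\form{b}{c}a,\qquad [a,b,c]=\form{a}{c}b-\form{b}{c}a+\chi(a,b,c).
\end{equation}
The form $\form{[a,b]}{c}$ is alternating, so
\begin{equation}\label{eq:psi}
\psi(a,b,c,d)=\form{[a,b]}{[c,d]}-\form{a\wedge b}{c\wedge d},
\end{equation}
where $\form{a\wedge b}{c\wedge d}:=\form{a}{c}\form{b}{d}-\form{a}{d}\form{b}{c}$. In particular $\psi$ is alternating.

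Let $\pi\colon\bigwedge^2\M\rightarrow\M$ be the product and $\pi^*$ its adjoint. Then $\pi\pi^*=3\Id$, and by (\ref{eq:psi}) the operator $G:=\pi^*\pi-\Id$ satisfies $\psi(a,b,c,d)=\form{G(a\wedge b)}{c\wedge d}$. We get $G^2=G+2\Id$ and $G\pi^*=2\pi^*$, and $G$ is invertible. With the convention that summation variables run over $e_1,\dots,e_7$, these relations read
\begin{align}
\sum_{a,b}\psi(x,y,a,b)\psi(z,w,a,b)&=4\form{x\wedge y}{z\wedge w}+2\psi(x,y,z,w),\label{eq:c1}\\
\sum_{a,b}\form{x}{[a,b]}\psi(a,b,y,z)&=4\form{x}{[y,z]},\qquad
\sum_{a,b}\form{x}{[a,b]}[a,b]=6x.\label{eq:c2}
\end{align}
One more contraction in (\ref{eq:c1}) gives
\begin{equation}\label{eq:c3}
\sum_{a,b,c}\psi(a,b,c,x)\psi(a,b,c,y)=24\form{x}{y}.
\end{equation}

Fix $e:=e_1$ and consider the form
\begin{align*}
\Phi(n,a,b,c,d):={}&\form{n}{e}\psi(a,b,c,d)-\form{n}{a}\psi(e,b,c,d)-\form{n}{b}\psi(a,e,c,d)\\
&-\form{n}{c}\psi(a,b,e,d)-\form{n}{d}\psi(a,b,c,e),
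\end{align*}
which is alternating in $a,b,c,d$. For any $5$-linear form $\beta$ on $\M$ we define
\begin{displaymath}
\lambda(\beta):=\frac1{72}\sum_{n,a,b,c,d}\Phi(n,a,b,c,d)\,\beta(n,a,b,c,d).
\end{displaymath}
A permutation of the last four arguments of $\beta$ multiplies $\lambda(\beta)$ by its sign. Whenever a functional on multilinear forms is applied to a map $F$ with values in $\M$, we mean that it is applied to the form $\form{F}{e}$.

\begin{lemma}\label{lem:lambda}
The functional $\lambda$ has the following properties.
\begin{enumerate}[1)]
\item $\lambda\bigl(\beta(n,\chi(a,b,c),d)\bigr)=-\lambda\bigl(\beta(\chi(a,b,c),n,d)\bigr)$ for any trilinear form $\beta$.
\item $\lambda\bigl(\form{n}{[a,b]}[c,d]\bigr)=1$.
\item Its values on the maps
\begin{gather*}
w_1:=[n,a,b,c,d],\qquad w_2:=[n,a,b,[c,d]],\qquad w_3:=[n,a,[b,c],d],\\
w_4:=[n,[a,b],c,d],\qquad w_5:=[n,[a,b],[c,d]]
\end{gather*}
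are $-3,3,0,0,0$ respectively.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Psi(n,m,d):=\sum_{a,b,c}\Phi(n,a,b,c,d)\psi(a,b,c,m)$, so that the left-hand side of 1) is $\frac1{72}\sum_{n,m,d}\Psi(n,m,d)\beta(n,m,d)$. By (\ref{eq:c3}), the first and the last summands of $\Phi$ together contribute $24\form{e\wedge d}{n\wedge m}$ to $\Psi$. By (\ref{eq:c1}), each of the other three contributes $-4\form{e\wedge d}{n\wedge m}-2\psi(e,d,n,m)$. Therefore
\begin{displaymath}
\Psi(n,m,d)=12\form{e\wedge d}{n\wedge m}-6\psi(e,d,n,m).
\end{displaymath}
This is skew-symmetric in $n$ and $m$, which proves 1).

Now consider the maps
\begin{align*}
F_1&:=\psi(a,b,c,d)n,& F_2&:=\form{n}{a}\chi(b,c,d),\\
F_3&:=\form{n}{\chi(a,b,c)}d,& F_4&:=\form{n}{[a,b]}[c,d].
\end{align*}
We have $72\lambda(F_1)=\sum_d\Psi(e,d,d)=12\cdot 6$. By 1), $\lambda(F_3)=0$ and
\begin{displaymath}
\lambda(F_2)=-\lambda\bigl(\form{n}{d}\chi(a,b,c)\bigr)=\lambda(F_1)=1.
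\end{displaymath}
By (\ref{eq:c2}), the five summands of $\Phi$ contribute $24,0,0,24,24$ to $72\lambda(F_4)$. For instance, the fourth contribution is
\begin{displaymath}
-\sum_{a,b,c,d}\form{c}{[a,b]}\psi(a,b,e,d)\form{[c,d]}{e}=4\sum_{c,d}\form{[c,d]}{e}^2=24.
\end{displaymath}
This proves 2).

We write $\equiv$ between maps that agree after alternation in $a,b,c,d$. From (\ref{eq:triple}) we obtain
\begin{displaymath}
[n,a,b]+[n,[a,b]]=2\form{n}{b}a-\form{n}{a}b-\form{a}{b}n,
\end{displaymath}
and the right-hand side has the same alternation in $a,b$ as $-3\form{n}{a}b$. Similarly, $[a,b,c]$ has the same alternation as $\chi(a,b,c)$. Hence
\begin{align*}
w_4+w_5&\equiv-3\form{[n,[a,b]]}{c}d\equiv-3F_3,&
w_2+w_5&\equiv-3\form{n}{a}[b,[c,d]]\equiv3F_2,\\
w_1+w_4&\equiv-3\form{n}{a}[b,c,d]\equiv-3F_2,&
w_1+w_3&\equiv-3\form{[n,a]}{b}[c,d]=-3F_4.
\end{align*}
Moreover $\chi(n,[a,b],[c,d])\equiv0$, so (\ref{eq:triple}) and (\ref{eq:psi}) give $w_5\equiv F_4-F_1$. Applying $\lambda$ to these five relations we get 3).
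\end{proof}

The three Jacobians in (\ref{eq:relations}) are indexed by the set of triples
\begin{displaymath}
\T:=\{(1,2,3),(1,4,5),(2,6,7)\}.
\end{displaymath}
We attach to these triples the weights
\begin{displaymath}
c_{(1,2,3)}:=1,\qquad c_{(1,4,5)}:=2,\qquad c_{(2,6,7)}:=2.
\end{displaymath}
For any triple $T=(i,j,l)$ of distinct indices we put $\Jac_T:=\Jac(x_i,x_j,x_l)$. If $p,q,r,s$ are the remaining indices, $\sgn(T,p,q,r,s)$ stands for the sign of the permutation $(i,j,l,p,q,r,s)$.

\begin{lemma}\label{lem:mu}
There is a linear functional $\mu$ on the space of $7$-linear forms in $x_1,\dots,x_7\in\M$ such that
\begin{enumerate}[1)]
\item $\mu\bigl(\beta([x_1,x_2],x_3,\dots,x_7)\bigr)=0$ for any $6$-linear form $\beta$,
\item $\mu\bigl(\beta(\Jac_T,x_p,x_q,x_r,x_s)\bigr)=\sgn(T,p,q,r,s)\,c_T\,\lambda(\beta)$ for any $5$-linear form $\beta$, any $T\in\T$ and any ordering $p,q,r,s$ of the remaining indices.
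\end{enumerate}
\end{lemma}
\begin{proof}
In 2) it is enough to consider one ordering for each $T$. We have to show that the prescribed values add up to zero whenever
\begin{equation}\label{eq:syzygy}
\begin{split}
&\beta_0([x_1,x_2],x_3,\dots,x_7)+\beta_1(\Jac_{(1,2,3)},x_4,x_5,x_6,x_7)\\
&\qquad+\beta_2(\Jac_{(1,4,5)},x_2,x_6,x_7,x_3)+\beta_3(\Jac_{(2,6,7)},x_1,x_4,x_5,x_3)=0.
\end{split}
\end{equation}
For this purpose we may assume that $k$ is infinite. Taking the part of each summand that is skew-symmetric in $x_4,x_5$ and in $x_6,x_7$ changes neither its shape nor its prescribed value. Thus we may regard (\ref{eq:syzygy}) as a multilinear identity in $x_1,x_2,x_3\in\M$ and in two bivectors $u,u'\in\bigwedge^2\M$, which replace $x_4\wedge x_5$ and $x_6\wedge x_7$.

We first prove that $\beta_0=\beta_1=0$. Take linearly independent $a_1,a_2,a_3,a_4\in\M$ such that the plane $E$ spanned by $a_1\wedge a_2$ and $a_3\wedge a_4$ has zero intersection with $\pi^*\M$. These are Zariski open conditions. They hold for $e_1,e_2,e_3,e_4$, because a non-zero element of $\pi^*\M$ has at least three non-zero coordinates. Set
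\begin{displaymath}
u:=G^{-1}(a_1\wedge a_2),\qquad u':=G^{-1}(a_3\wedge a_4).
\end{displaymath}
Then $\Jac_{(1,4,5)}$ and $\Jac_{(2,6,7)}$ become
\begin{equation}\label{eq:ranktwo}
3\form{a_1}{x_1}a_2-3\form{a_2}{x_1}a_1\quad\text{and}\quad 3\form{a_3}{x_2}a_4-3\form{a_4}{x_2}a_3.
\end{equation}
Define $y\in\M$ and a linear map $g\colon\M\rightarrow\M$ by
\begin{displaymath}
3\beta_1(m,u,u')=\form{m}{y},\qquad \beta_0(m,x_3,u,u')=\form{m}{g(x_3)}.
\end{displaymath}
If $x_1\perp a_1,a_2$ and $x_2\perp a_3,a_4$, the last two summands of (\ref{eq:syzygy}) vanish, and we are left with
\begin{displaymath}
\form{x_1\wedge x_2}{\pi^*g(x_3)+G(x_3\wedge y)}=0.
\end{displaymath}
Extend $a_1,\dots,a_4$ to a basis of $\M$ and let $\{a_i^*\}$ be the dual basis. The bivectors $x_1\wedge x_2$ under consideration span the same space as all the $a_i^*\wedge a_j^*$ ($i<j$) other than $a_1^*\wedge a_2^*$ and $a_3^*\wedge a_4^*$, that is, $E^\perp$. Therefore
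\begin{equation}\label{eq:inE}
\pi^*g(x_3)+G(x_3\wedge y)\in E\quad\text{for all }x_3\in\M.
\end{equation}
Since $G=\pi^*\pi-\Id$, it follows that $\M\wedge y\subseteq E+\pi^*\M$.

On the other hand, $(\M\wedge y)\cap\pi^*\M=0$. Indeed, given $w\neq0$ in $\M$, choose $w'$ with $\form{w}{w'}=1$. By (\ref{eq:triple}),
\begin{displaymath}
[x,w,w']+[x,w',w]=\form{x}{w'}w+\form{x}{w}w'-2x,
\end{displaymath}
which has rank at least $5$ as an operator in $x$. So $x\mapsto[x,w]$, and with it the bivector $\pi^*w$, has rank at least $3$, while the elements of $\M\wedge y$ have rank at most $2$. We conclude that $\dim(\M\wedge y)\leq\dim E=2$, and this forces $y=0$. Now (\ref{eq:inE}) and $E\cap\pi^*\M=0$ give $g=0$.

Thus $\beta_0(\cdot,\cdot,u,u')$ and $\beta_1(\cdot,u,u')$ vanish for a dense set of quadruples $a_1,\dots,a_4$, hence for all of them. The corresponding tensors $u\otimes u'$ span $\bigwedge^2\M\otimes\bigwedge^2\M$, so $\beta_0=\beta_1=0$.

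The third summand of (\ref{eq:syzygy}) is now the opposite of the fourth. View it as a trilinear form in $x_1\otimes u$, $x_2\otimes u'$ and $x_3$. It vanishes when its first or its second argument lies in the kernel of $\Jac\colon\M\otimes\bigwedge^2\M\rightarrow\M$, and this map is onto by (\ref{eq:ranktwo}). Hence there is a trilinear form $\beta$ on $\M$ with
\begin{displaymath}
\beta_2(n,a,b,c,d)=\beta(n,\Jac(a,b,c),d),\qquad
\beta_3(n,a,b,c,d)=-\beta(\Jac(a,b,c),n,d).
\end{displaymath}
By Lemma~\ref{lem:lambda}, $\lambda(\beta_2)=\lambda(\beta_3)$. The permutations $(1,4,5,2,6,7,3)$ and $(2,6,7,1,4,5,3)$ have opposite signs and $c_{(1,4,5)}=c_{(2,6,7)}$, so the prescribed values cancel.
\end{proof}

We turn to our second algebra. Let $V$ be a vector space with basis $v_1,\dots,v_7$ and let $\Lambda$ be its Grassmann algebra. For $t\in\Lambda$, let $\int t$ be the coefficient of $v_1v_2\cdots v_7$ in $t$. Let $t\mapsto\bar t$ be the antiautomorphism of $\Lambda$ that fixes $V$; notice that $\int\bar t=-\int t$. Consider the scalars
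\begin{displaymath}
\nu_i:=\begin{cases}0&\text{if } i\leq2,\\ 1&\text{if } i\geq3,\end{cases}
\qquad
\omega_{ij}:=\begin{cases}2&\text{if }\{i,j\}=\{1,2\},\\ 1&\text{if } i,j\geq3,\\ 0&\text{otherwise}.\end{cases}
\end{displaymath}
They have been chosen so that
\begin{equation}\label{eq:weights}
\sum_{i\in T}\nu_i=c_T=\sum_{i\in T}\omega_{is}\quad\text{for all } T\in\T\text{ and } s\notin T.
\end{equation}
On the free right $\Lambda$-module $N$ with basis $\xi_1,\dots,\xi_7$ we define a linear form $\nu$ and a bilinear form $\omega$ by
\begin{displaymath}
\nu(\xi_it):=\nu_i\int v_it,\qquad \omega(\xi_it,\xi_jt'):=\omega_{ij}\int v_i\,t\,\overline{t'}\,v_j.
\end{displaymath}
For $n,n'\in N$ and $v,v'\in V$ we have
\begin{equation}\label{eq:omega}
nvv'=-nv'v,\qquad \omega(n,n')=-\omega(n',n),\qquad \omega(nv,n')=\omega(n,n'v).
\end{equation}
Let $\n:=V\oplus N\oplus kz$ be the anticommutative algebra given by
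\begin{displaymath}
[v,v']:=0,\qquad [n,v]:=nv,\qquad [n,n']:=\omega(n,n')z,\qquad [z,\n]:=0.
\end{displaymath}

\begin{lemma}\label{lem:grassmann}
The algebra $\n$ is a Malcev algebra, and any product of three elements of $[\n,\n]$ is zero.
\end{lemma}
\begin{proof}
Any product with three or more factors in $N+kz$ is zero, which proves the second claim. It remains to check (\ref{eq:sagle}) when one or two of the arguments lie in $N$ and the others lie in $V$. Since (\ref{eq:sagle}) is invariant under cyclic permutations, there are three cases, according to whether the arguments in $N$ are $a$, or $a$ and $b$, or $a$ and $c$. The identity becomes, respectively,
\begin{displaymath}
0=abcd-adbc,\qquad \omega(ac,bd)=\omega(bcd,a),\qquad 0=-\omega(cbd,a)-\omega(adb,c).
\end{displaymath}
All three equalities follow from (\ref{eq:omega}).
\end{proof}

Let $\f$ be the free Malcev algebra on $x_1,\dots,x_7$. It is graded by the degrees in each of the generators, and we call \emph{multilinear} the elements of degree one in all seven of them. We define two linear forms $\phi_\M$ and $\phi_\n$ on $\f$, both zero on the other homogeneous components. A multilinear $f$ determines a $7$-linear map on $\M$, and we put
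\begin{displaymath}
\phi_\M(f):=\mu(f).
\end{displaymath}
We can also evaluate $f$ at the elements $y_i:=v_i+\xi_i$ of $\n$. If the result is $n+\alpha z$ with $n\in N$ and $\alpha\in k$, we put
\begin{displaymath}
\phi_\n(f):=\nu(n)+\alpha.
\end{displaymath}
Finally, let $I$ be the ideal of $\f$ generated by $[x_1,x_2]$, the elements $\Jac_T$ with $T\in\T$, and all the monomials in which some generator is repeated. The algebra $\f/I$ is finite-dimensional and its products of eight elements vanish.

\begin{lemma}\label{lem:gluing}
The linear form $\phi:=4\phi_\M+3\phi_\n$ vanishes on $I$.
\end{lemma}
\begin{proof}
The ideal $I$ is graded, so only its multilinear elements matter. Identity (\ref{eq:sagle}) expresses the multiplication operator by $[b,c,d]$ in terms of the multiplication operators by $b$, $c$, $d$, $[b,d]$ and $[c,d]$. By induction on the degree, every multiplication operator of $\f$ is a polynomial in the multiplication operators by the $x_p$ and the $[x_p,x_q]$. Thus the multilinear part of $I$ is spanned by the elements obtained from $[x_1,x_2]$, or from some $\Jac_T$ with $T\in\T$, by successive multiplications of these two kinds that use each of the remaining generators once.

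On the elements that start with $[x_1,x_2]$, the form $\phi_\M$ vanishes by Lemma~\ref{lem:mu}. So does $\phi_\n$, because $[y_1,y_2]\in\xi_1\Lambda+\xi_2\Lambda+kz$, $\nu_1=\nu_2=0$ and $\omega_{1s}=\omega_{2s}=0$ for $s\geq3$.

The elements that start with $\Jac_T$ are
\begin{displaymath}
f_m:=w_m(\Jac_T,x_p,x_q,x_r,x_s),\qquad m=1,\dots,5,
\end{displaymath}
with the $w_m$ of Lemma~\ref{lem:lambda}. Let $\varepsilon:=\sgn(T,p,q,r,s)$. By Lemmas~\ref{lem:lambda} and \ref{lem:mu}, the values of $\phi_\M$ on them are $-3\varepsilon c_T$, $3\varepsilon c_T$, $0$, $0$, $0$.

Let us compute $\phi_\n$. Modulo $kz$, the element $[y_r,y_s]$ equals $\xi_rv_s-\xi_sv_r$ and, for $T=(i,j,l)$, the element $\Jac(y_i,y_j,y_l)$ equals
\begin{displaymath}
n:=2(\xi_iv_jv_l+\xi_jv_lv_i+\xi_lv_iv_j).
\end{displaymath}
Using (\ref{eq:weights}) we get
\begin{align*}
\phi_\n(f_1)&=\nu(nv_pv_qv_rv_s)+\omega(nv_pv_qv_r,\xi_s)
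=2\varepsilon\sum_{i\in T}(\nu_i+\omega_{is})=4\varepsilon c_T,\\
\phi_\n(f_2)&=\omega(nv_pv_q,\xi_rv_s-\xi_sv_r)
=-2\varepsilon\sum_{i\in T}(\omega_{ir}+\omega_{is})=-4\varepsilon c_T.
\end{align*}
The elements $f_3,f_4,f_5$ evaluate to zero in $\n$, since we reach $kz$ before the last multiplication. Hence $\phi(f_m)=0$ for all $m$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $I'$ be an ideal of $\f$ that contains the four elements in (\ref{eq:relations}) and is contained in $\ker\phi$. Then $\f/I'$ is not special. In particular, neither the Malcev algebra defined by the relations (\ref{eq:relations}) nor its finite-dimensional nilpotent quotient $\f/I$ is special.
\end{theorem}
\begin{proof}
Assume that $\f/I'$ is a subalgebra of $A^-$ for some alternative algebra $A$. The form $\phi$ induces a linear form on $\f/I'$, which we extend to a linear form $\ell$ on $A$. Consider the expression
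\begin{displaymath}
\tau(pq|rs):=\sgn(T,p,q,r,s)\;[x_p,x_q]\circ\bigl([x_r,x_s]\circ\Jac_T\bigr),
\end{displaymath}
where $T$ is any ordering of the three indices other than $p,q,r,s$. It only depends on the subsets $pq$ and $rs$. Evaluated at the generators of $\f/I'$, it gives an element $\tau_A(pq|rs)\in A$. Evaluated at traceless octonions, it gives by (\ref{eq:triple}) the $7$-linear map
\begin{equation}\label{eq:tauO}
\tau_\Oct(pq|rs)=-\sgn(T,p,q,r,s)\,\form{\Jac_T}{[x_r,x_s]}\,[x_p,x_q]
\end{equation}
with values in $\M$. We will study the defect
\begin{displaymath}
\eta(pq|rs):=\ell\bigl(\tau_A(pq|rs)\bigr)-4\mu\bigl(\tau_\Oct(pq|rs)\bigr).
\end{displaymath}

First we show that $\eta$ is symmetric. Let $a:=[x_p,x_q]$ and $b:=[x_r,x_s]$. By part 1) of Lemma~\ref{lem:basic}, in any alternative algebra $\tau(pq|rs)-\tau(rs|pq)$ is the value of the multilinear element
\begin{displaymath}
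f:=\sgn(T,p,q,r,s)\bigl([a,b,\Jac_T]-\tfrac13\Jac(a,b,\Jac_T)\bigr)
\end{displaymath}
of $\f$. Therefore
\begin{displaymath}
\eta(pq|rs)-\eta(rs|pq)=\phi(f)-4\phi_\M(f)=3\phi_\n(f),
\end{displaymath}
and this is zero by Lemma~\ref{lem:grassmann}.

Next, fix a two-element subset $P$ and let $p,q,r,s,t$ be the other indices. The linearization of part 2) of Lemma~\ref{lem:basic} is
\begin{align*}
&[x_p,x_q]\circ\Jac(x_s,x_r,x_t)+[x_s,x_r]\circ\Jac(x_p,x_q,x_t)\\
&\qquad+[x_s,x_q]\circ\Jac(x_p,x_r,x_t)+[x_p,x_r]\circ\Jac(x_s,x_q,x_t)=0.
\end{align*}
The orderings of the indices in the first two summands have the same sign, and those in the last two have the opposite sign. Hence
\begin{displaymath}
\tau(P|pq)+\tau(P|rs)=\tau(P|qs)+\tau(P|pr)
\end{displaymath}
holds both in $A$ and in $\Oct$, and $\eta(P|P')$ is additive in $P'$. By Lemma~\ref{lem:additive} there are scalars $\gamma_{ij}=\gamma_{ji}$ with
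\begin{displaymath}
\eta(pq|rs)=\gamma_{pr}+\gamma_{ps}+\gamma_{qr}+\gamma_{qs}.
\end{displaymath}

We now use the relations. If $p,q,r,s$ are the indices outside some $T\in\T$ then $\tau_A(pq|rs)=0$. By (\ref{eq:tauO}) and parts 2) of Lemmas~\ref{lem:lambda} and \ref{lem:mu} we have $\mu(\tau_\Oct(pq|rs))=-c_T$. So $\eta(pq|rs)=4c_T$ for every ordering of these four indices, and
\begin{displaymath}
\gamma_{pq}+\gamma_{rs}=\tfrac12\bigl(\eta(pr|qs)+\eta(ps|qr)-\eta(pq|rs)\bigr)=2c_T.
\end{displaymath}
The triples $(2,6,7)$, $(1,2,3)$ and $(1,4,5)$ give
\begin{displaymath}
\gamma_{13}+\gamma_{45}=4,\qquad \gamma_{45}+\gamma_{67}=2,\qquad \gamma_{67}+\gamma_{23}=4,
\end{displaymath}
so $\gamma_{13}+\gamma_{23}=6$. However, the relation $[x_1,x_2]=0$ and part 1) of Lemma~\ref{lem:mu} show that $\eta(12|rs)=0$ for all $r,s$. Thus
\begin{displaymath}
\gamma_{13}+\gamma_{23}=\tfrac12\bigl(\eta(12|34)+\eta(12|35)-\eta(12|45)\bigr)=0.
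\end{displaymath}
We obtain $6=0$, a contradiction. The last assertion follows from Lemma~\ref{lem:gluing}.
\end{proof}

\section{Speciality}
The algebra $\M$ is special by definition. The other ingredient of our example is special too.

\begin{lemma}\label{lem:nspecial}
The Malcev algebra $\n$ is special.
\end{lemma}
\begin{proof}
Consider the matrices
\begin{displaymath}
R:=\frac12\begin{pmatrix}1&1\\ 1/3&-1\end{pmatrix},\quad
L:=\frac12\begin{pmatrix}-1&1\\ 1/3&1\end{pmatrix},\quad
B:=\frac16\begin{pmatrix}3&1\\ -1&1\end{pmatrix}.
\end{displaymath}
They satisfy
\begin{equation}\label{eq:matrices}
R^2=L^2=-(LR+RL),\qquad LB=BL^\top-RB=-BR^\top=\begin{pmatrix}-1/3&0\\0&1/9\end{pmatrix}.
\end{equation}
Let $A:=V\oplus(N\otimes k^2)\oplus kz$, where $k^2$ consists of row vectors. For $m=n\otimes u$, $m'=n'\otimes u'$ and $v\in V$ we put
\begin{displaymath}
mv:=nv\otimes uR,\qquad vm:=nv\otimes uL,\qquad mm':=\omega(n,n')\,(uBu'^\top)\,z,
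\end{displaymath}
and we let all the other products be zero. By (\ref{eq:omega}), the only associators that can be non-zero are
\begin{align*}
(m,v,v')&=nvv'\otimes uR^2,&(v,m,m')&=\omega(nv,n')\,(uLBu'^\top)\,z,\\
(v,m,v')&=nvv'\otimes u(LR+RL),&(m,v,m')&=\omega(nv,n')\,(u(RB-BL^\top)u'^\top)\,z,\\
(v,v',m)&=nvv'\otimes uL^2,&(m,m',v)&=-\omega(nv,n')\,(uBR^\top u'^\top)\,z.
\end{align*}
Here $nvv'$ is skew-symmetric in $v,v'$ and $\omega(nv,n')$ is skew-symmetric in $n,n'$. So (\ref{eq:matrices}) shows that $A$ is alternative. For $u=(1,0)$ we have $u(R-L)=u$ and $2uBu^\top=1$. Hence the map that fixes $V$ and $z$ and sends $n$ to $n\otimes u$ embeds $\n$ into $A^-$.
\end{proof}

\begin{theorem}\label{thm:images}
There is a finite-dimensional special Malcev algebra with a non-special homomorphic image. In particular, special Malcev algebras do not form a variety.
\end{theorem}
\begin{proof}
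Let $\{b_j\}$ be a basis of the special algebra $\M\times\n$. Let $C$ be the commutative associative algebra generated by elements $t_{ij}$, $1\leq i\leq 7$, subject to $t_{ij}t_{il}=0$ for all $i,j,l$. The finite-dimensional Malcev algebra $(\M\times\n)\otimes C$ is special, because tensoring with $C$ preserves alternativity. Consider the homomorphism
\begin{displaymath}
\theta\colon\f\rightarrow(\M\times\n)\otimes C,\qquad x_i\mapsto\sum_jb_j\otimes t_{ij}.
\end{displaymath}
The coefficient of $t_{1j_1}\cdots t_{7j_7}$ in $\theta(f)$ is the value at $b_{j_1},\dots,b_{j_7}$ of the multilinear component of $f$. So, if $\theta(f)=0$, this component vanishes identically on $\M$ and on $\n$, and $\phi(f)=0$. By Lemma~\ref{lem:gluing} and Theorem~\ref{thm:main}, the homomorphic image $\f/(I+\ker\theta)$ of the special algebra $\theta(\f)$ is not special.
\end{proof}

In the rest of this section $k$ has characteristic zero. We will use the following properties of $U(\m)$ from \cite{PS04}. For a unital algebra $A$, let $\Nalt(A)$ be the Malcev algebra of those $a\in A$ with $(a,x,y)=-(x,a,y)=(x,y,a)$ for all $x,y\in A$. The unital algebra $U(\m)$ is generated by $\m\subseteq\Nalt(U(\m))$, and any homomorphism $\m\rightarrow\Nalt(A)$ extends uniquely to a homomorphism $U(\m)\rightarrow A$. The graded algebra associated with $U(\m)$ is the symmetric algebra $\Sym(\m)$. If $\m$ is a Lie algebra then $U(\m)$ is its associative enveloping algebra.

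It follows that $a^n\mapsto a^n$ ($a\in\m$) defines a linear isomorphism $\Sym(\m)\rightarrow U(\m)$, natural in $\m$. As observed in \cite{PS15}, $Q(a^n)=2^na^n$, so the image $U^{(n)}$ of $\Sym^n(\m)$ is the eigenspace of $Q$ of eigenvalue $2^n$.

The universal property provides two kinds of operators. The first is the antiautomorphism $S$ with $S(a)=-a$ for $a\in\m$. It acts on $U^{(n)}$ as $(-1)^n$, and we call \emph{even} and \emph{odd} its eigenvectors of eigenvalues $1$ and $-1$. Second, any linear form $\alpha$ on $\m/[\m,\m]$ gives a derivation $\partial$ of $U(\m)$ with $\partial(a)=\alpha(a)1$; it comes from the homomorphism $a\mapsto a+\alpha(a)h$ into $U(\m)[h]/(h^2)$. On $\Sym(\m)$ it corresponds to the usual derivative in the direction $\alpha$.

Let $\I(\m)$ be the ideal of $U(\m)$ generated by all the elements
\begin{equation}\label{eq:alternators}
(x,y,w)+(y,x,w)\quad\text{and}\quad(x,y,w)+(x,w,y),\qquad x,y,w\in U(\m).
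\end{equation}
It is stable under $S$ and under derivations, and $\m$ is special if and only if $\I(\m)\cap\m=0$.

Let $\h$ be the free Malcev algebra on three generators $x_1,x_2,x_3$. By Kornev's theorem \cite{K14}, $\h$ is special. The algebra $U(\h)$ is graded by the total degree in the generators, and we denote by $\I_d$ the component of degree $d$ of $\I(\h)$.

\begin{lemma}\label{lem:three}
The ideal $\I(\h)$ has the following properties.
\begin{enumerate}[1)]
\item $\I_d=0$ for $d\leq4$.
\item The elements of $\I_5$ are even and lie in the subalgebra generated by $[\h,\h]$.
\item The odd elements of $\I_6$ lie in $\sum_i x_i\circ\I_5$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\partial_1,\partial_2,\partial_3$ be the derivations with $\partial_i(x_j)=\delta_{ij}$. Suppose that $f\in\I_d$, with $d\leq6$, is killed by all of them. Then $f$ comes from $\Sym([\h,\h])$, so $f=f_0+f_1+f_2+f_3$ with $f_n\in U^{(n)}$ and $f_n=0$ for $2n>d$.

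The natural map onto the enveloping algebra of the free Lie algebra on $x_1,x_2,x_3$ kills $f$, hence it kills each $f_n$. If $2n=d$ then $f_n$ comes from $\Sym^n(\h_2)$, where $\h_2$ is the span of the $[x_i,x_j]$. Since $\h_2$ embeds in the free Lie algebra, $f_n=0$ in this case too. In particular $f_0=f_3=0$, and $f_2=0$ if $d\leq4$. Now $f_1=\frac12(f-S(f))$ lies in $\I(\h)\cap\h=0$. Thus $f$ is even, and it is zero if $d\leq4$.

Since $\partial_i\I_d\subseteq\I_{d-1}$, part 1) follows by induction on $d$, and then part 2) follows as well. Finally, let $f\in\I_6$ be odd. The element $f-\frac12\sum_ix_i\circ\partial_i(f)$ is odd, belongs to $\I_6$ and is killed by all the $\partial_j$. Hence it is zero.
\end{proof}

\begin{theorem}\label{thm:six}
Over a field of characteristic zero, any Malcev algebra $\m$ in which all products of seven elements vanish is special. Hence seven is the least nilpotency class of a non-special Malcev algebra.
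\end{theorem}
\begin{proof}
Let $\Omega^d$ be the ideal of $U(\m)$ spanned by the products of at least $d$ elements of $\m$. By naturality, the component in $U^{(1)}=\m$ of a product of $d$ elements of $\m$ is a Malcev polynomial of degree $d$ in them. Therefore $\Omega^7\cap\m=0$.

Since $U(\m)$ is spanned by the powers of the elements of $\m$, in (\ref{eq:alternators}) we may take $x,y,w$ to be such powers. So $\I(\m)$ is generated by the images of $\I(\h)$ under the maps induced by all the homomorphisms $\h\rightarrow\m$. Let $W_d\subseteq\Omega^d$ be the span of the images of $\I_d$. By part 1) of Lemma~\ref{lem:three},
\begin{displaymath}
\I(\m)\subseteq W_5+\m W_5+W_5\m+W_6+\Omega^7.
\end{displaymath}
Any $r\in W_5$ is even, so for $t\in\m$ the odd part of $tr$, and that of $rt$, is $\frac12t\circ r$. Together with part 3) of Lemma~\ref{lem:three}, this shows that the odd elements of $\I(\m)$ lie in $\m\circ W_5+\Omega^7$. Notice also that $[\m,\m]\circ W_5\subseteq\Omega^7$.

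Let $a\in\I(\m)\cap\m$. Since $a$ is odd, we can write
\begin{displaymath}
a=\sum_it_i\circ r_i+w,
\end{displaymath}
where $r_i\in W_5$, $w\in\Omega^7$ and the $t_i\in\m$ are linearly independent modulo $[\m,\m]$. Choose derivations $\partial_i$ as above with $\partial_i(t_j)=\delta_{ij}$. They kill $W_5$ by part 2) of Lemma~\ref{lem:three}, so
\begin{displaymath}
\partial_i(a)=2r_i+\partial_i(w).
\end{displaymath}
The left-hand side is a scalar and the right-hand side lies in the augmentation ideal $\Omega^1$, so both are zero. Hence $r_i\in\partial_i(\Omega^7)\subseteq\Omega^6$ for all $i$, and $a\in\Omega^7\cap\m=0$. This proves that $\m$ is special. The last assertion follows from Theorem~\ref{thm:main}.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:basic}}
Let $x,y,z$ be elements of an alternative algebra and put $w:=(x,y,z)$. The left-hand side of 1) is the sum of the four differences
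\begin{align*}
x(yz)-y(xz)&=[x,y]z-2w,& x(zy)-(xz)y&=w,\\
(zy)x-(zx)y&=-z[x,y]-2w,& (yz)x-y(zx)&=w.
\end{align*}
So it equals $[x,y,z]-2w$, and $2w=\frac13\Jac(x,y,z)$.

For 2) we use the Moufang identities in the form $(a,b,ca)=a(a,b,c)$ (see Chapter~2 of \cite{ZSSS82}), together with the linearization
\begin{displaymath}
(a,b,ca')+(a',b,ca)=a(a',b,c)+a'(a,b,c).
\end{displaymath}
They give $(x,y,(zx)y)=y(xw)$ and $(xy,y,c)=y(x,y,c)$ for any $c$. With $a=xy$, $a'=x$, $b=y$ and $c=z$, the linearized identity becomes
\begin{displaymath}
y(xw)+(x,y,z(xy))=(xy)w+x(yw).
\end{displaymath}
Since $w=(zx)y-z(xy)$, the element $\delta:=(x,y,w)$ satisfies
\begin{displaymath}
\delta=2y(xw)-(xy)w-x(yw)=-2[x,y]w+3\delta.
\end{displaymath}
Hence $\delta=[x,y]w$. The opposite algebra is alternative and has the same associator, so we also have $\delta=w[y,x]$. Comparing the two expressions we get $[x,y]\circ w=0$.

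\end{document}
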